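# The area law for fractional quantum Hall states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the area law for the real-space entanglement entropy of the Laughlin states at every filling $1/m$, and of the Moore–Read, Read–Rezayi and Jack states, on the sphere. For every particle number and every measurable region, the entropy is at most a constant times the perimeter divided by the magnetic length. We also prove a lower bound of the same order. Hence a fixed region obeys the area law if and only if it has finite perimeter. No spectral gap, screening hypothesis or decay of correlations is used.

## 1. Introduction

### 1.1 Setting

Let $S^2$ be the unit sphere. We write $|A|$ for area, $\operatorname{Per}(A)\in[0,\infty]$ for the De Giorgi perimeter, and $D(u,r)$ for the open cap of centre $u$ and geodesic radius $r$. Let $\mu$ be the normalized area measure and $z$ the stereographic coordinate.

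Fix an integer flux $p\ge1$. The magnetic length is $\ell=\sqrt{2/p}$. The one-particle space is
$$\mathfrak h=L^2\big(\mathbb C,(1+|z|^2)^{-p}d\mu\big).$$
The lowest Landau level $H_p\subset\mathfrak h$ consists of the polynomials of degree at most $p$, and $P$ is the orthogonal projection onto it. The group $SU(2)$ acts unitarily on $\mathfrak h$, covering the rotations, and acts irreducibly on $H_p$. The Toeplitz operator with symbol $1_A$ is $T_A=P1_AP$.

Let $\Psi\in H_p^{\otimes N}$ be a symmetric or antisymmetric unit vector. For measurable $A$, the Fock space of $\mathfrak h$ is the tensor product of the Fock spaces of $1_A\mathfrak h$ and $1_{A^c}\mathfrak h$. The reduced state and the entanglement entropy are
$$\rho_A=\bigoplus_{n=0}^N\binom Nn\int_{(A^c)^{N-n}}|\Psi(\cdot,w)\rangle\langle\Psi(\cdot,w)|\,dw,\qquad S(A)=-\operatorname{tr}\rho_A\log\rho_A. \tag{1}$$
Here $\Psi(\cdot,w)$ is restricted to $A^n$, and $dw$ is the weighted product measure.

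The main example is the Laughlin state [1]:
$$\Psi\propto\Delta^m,\qquad \Delta=\prod_{i<j}(z_i-z_j),\qquad p=m(N-1).$$

### 1.2 Previous results

For $m=1$, the integer quantum Hall state, $\Psi$ is a Slater determinant and
$$S(A)=-\operatorname{tr}\big[T_A\log T_A+(1-T_A)\log(1-T_A)\big].$$
Rodríguez and Sierra [2] computed $S(A)\approx0.203\operatorname{Per}(A)/\ell$ for symmetric regions. Charles and Estienne [3] proved the asymptotic area law for smooth domains in compact Kähler manifolds. Leschke, Sobolev and Spitzer [4] treated filled Landau levels in the plane. Apredoaei [5] extended the underlying trace asymptotics for $T_A$ to symplectic manifolds of bounded geometry. All these results concern free fermions.

For fractional states there is no such trace formula. The area law is the leading term in the predictions of Kitaev–Preskill and Levin–Wen [6]. It is supported by numerics [7, 8] and by arguments that assume a screening hypothesis [10]. The rigorous bounds obtained by counting Schmidt vectors [7, 8, 9] give only $S(A)=O(N)$ for a macroscopic region, whereas the area law predicts order $\sqrt N$. Schraven and Warzel [11] prove an entanglement gap for orbital cuts of thin cylinders.

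Two recent preprints [12] announce an area law for gapped finite-range Hamiltonians on the square lattice, and a spectral gap for the Laughlin state with $m=3$. The first does not apply to the Hamiltonian of the second, which is not a finite-range lattice model. We use neither. To our knowledge, the area law has not previously been proved for any of the fractional states below.

### 1.3 Results

Suppose that $\Psi$ is $SU(2)$-invariant. It is then a homogeneous polynomial, so
$$V_n=\operatorname{span}\{\Psi(\cdot,w):w\in\mathbb C^{N-n}\}\subset\mathbb C[z_1,\dots,z_n]$$
is graded by total degree: $V_n=\bigoplus_dV_n^d$.

**Definition.** Let $\sigma,s,\kappa>0$. An $SU(2)$-invariant state $\Psi$ is a *clustered state of type $(\sigma,s,\kappa)$* if $p=\sigma N-s$ and, for $0\le n\le N$ and $0<t<1$,
$$\sum_d(\dim V_n^d)\,t^d\le t^{(\sigma n^2-sn)/2}\prod_{j\ge1}(1-t^j)^{-\kappa}. \tag{2}$$

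In physical terms, $1/\sigma$ is the filling fraction and $s$ is the shift. The Laughlin state has type $(m,m,1)$. The bosonic and fermionic Moore–Read and Read–Rezayi states [13] are clustered, as are the Jack states of [14]. We verify this in §2.1.

Define the boundary of $A$ at scale $\ell$ by
$$\partial_\ell A=\Big\{u\in S^2:\ \tfrac14\le\frac{|A\cap D(u,\ell)|}{|D(u,\ell)|}\le\tfrac34\Big\}.$$

**Theorem A (area law).** *For each type there are constants $c,C>0$ such that, for every clustered state of that type and every measurable $A\subset S^2$,*
$$c\,\frac{|\partial_\ell A|}{\ell^2}\ \le\ S(A)\ \le\ C\,\frac{\operatorname{Per}(A)}{\ell}. \tag{3}$$
*For the Laughlin states, $C$ can be taken independent of $m$.*

*Moreover, there is $c'>0$, depending only on the type, such that for fixed $A$ and $N\to\infty$,*
$$c'\operatorname{Per}(A)\le\liminf\ell\,S(A)\le\limsup\ell\,S(A)\le C\operatorname{Per}(A). \tag{4}$$
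*In particular, $S(A)=O(\sqrt N)$ if and only if $A$ has finite perimeter.*

Since (3) is uniform in $N$ and $A$, it also applies at all scales in the thermodynamic limit, where the sphere is dilated to keep $\ell$ fixed.

In two cases we obtain explicit constants. Put $g(x)=(1+x)\log(1+x)-x\log x$ and $\nu=N/(p+1)$.

**Theorem B.** *Let $\Psi$ be clustered of type $(\sigma,s,\kappa)$.*

*(i) If $A$ is a cap, then*
$$S(A)\le\sqrt{\kappa sN/48}\,\operatorname{Per}(A)+g(N\mu(A)).$$

*(ii) If $\Psi$ is fermionic, then for every measurable $A$,*
$$S(A)\ge2\nu^2\operatorname{tr}(T_A-T_A^2).$$

For every Laughlin state and every fixed cap, (i) gives
$$\limsup_{N\to\infty}\frac{\ell\,S(A)}{\operatorname{Per}(A)}\le\frac1{\sqrt{24}}=0.2041\ldots$$
For $m=1$ this is within one percent of the exact coefficient. For smooth $A$ one has $\operatorname{tr}(T_A-T_A^2)\sim(2\pi)^{-3/2}\operatorname{Per}(A)/\ell$ by [3, 5]. Thus (ii) gives the lower coefficient $2(2\pi)^{-3/2}\sigma^{-2}$.

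The passage from caps to arbitrary sets rests on a general principle.

**Theorem C.** *Let $F$ be a bounded nonnegative function on the measurable subsets of $S^2$ such that:*

- *(F1) $F(\emptyset)=0$ and $F(A^c)=F(A)$;*
- *(F2) $F(A\cup B)+F(A\cap B)\le F(A)+F(B)$;*
- *(F3) $F$ is rotation invariant;*
- *(F4) $F(A_j)\to F(A)$ whenever $|A_j\triangle A|\to0$.*

*If $F(D(u,r))\le Kr$ for all caps, then $F(A)\le C_0K\operatorname{Per}(A)$ for all sets of finite perimeter. The constant $C_0$ is absolute.*

We treat only the round sphere. For fractional states, we do not prove that $\ell S(A)$ converges, and we do not reach the subleading topological term of [6].

### 1.4 Ideas and credits

For a cap, we compare $\rho_A$ with a thermal state of the edge modes, as suggested by [6, 15]. The count of edge modes is known [8, 9, 16]. The mean angular momentum of a subsystem is studied in physics as momentum polarization [17]. Our observation is that symmetry determines this mean exactly, and that it exceeds the minimum allowed by (2) by only $O(N)$. Partition counting then bounds the entropy by $O(\sqrt N)$.

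Combining strong subadditivity with symmetry is familiar from Casini and Huerta [18]. We do this through the Lovász extension [19], and reach arbitrary sets through a decomposition theorem of Jones [20]. The lower bounds use the relative entropy of entanglement [21].

## 2. Preliminaries

### 2.1 Examples

**Laughlin states.** The polynomial $\Delta^m$ is $SU(2)$-invariant, because $z_i-z_j$ is the determinant of two spinors. Every element of $V_n$ is $\Delta(z_1,\dots,z_n)^m$ times a symmetric polynomial. The left side of (2) is therefore at most
$$t^{mn(n-1)/2}\prod_{j=1}^n(1-t^j)^{-1}.$$
So the type is $(m,m,1)$.

**Moore–Read, Read–Rezayi and Jack states.** Let $k\ge1$ and $r\ge2$, with $k+1$ and $r-1$ coprime. Call a partition $\lambda_1\ge\dots\ge\lambda_n\ge0$ admissible if $\lambda_i-\lambda_{i+k}\ge r$ for $1\le i\le n-k$.

Feigin, Jimbo, Miwa and Mukhin [16, §3] construct ideals $I_n$ in the rings of symmetric polynomials in $n$ variables with these properties:

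- $I_n$ has a basis of Jack polynomials $J_\lambda$, indexed by the admissible $\lambda$. The polynomial $J_\lambda$ is homogeneous of degree $|\lambda|$ and has degree $\lambda_1$ in each variable.
- $I_n$ is stable under $\sum_i\partial_{z_i}$.
- The coefficient of any power of $z_n$ in an element of $I_n$ belongs to $I_{n-1}$.

Let $k$ divide $N$. Let $J\in I_N$ be the basis element of least degree, given by $\lambda_{N-i}=r\lfloor i/k\rfloor$ for $0\le i<N$. It has degree $p_0=r(N/k-1)$ in each variable and total degree $Np_0/2$. By minimality it is killed by $\sum_i\partial_{z_i}$. It is thus a lowest weight vector of weight zero in $H_{p_0}^{\otimes N}$, hence invariant.

For an integer $q\ge0$, put $\Psi\propto\Delta^qJ$. The case $r=2$ gives the Read–Rezayi states, and $k=r=2$ gives the Moore–Read states. The properties above give $V_n\subset\Delta^qI_n$.

For an admissible $\lambda$ with $n$ entries, the integers $\lambda_{n-i}-r\lfloor i/k\rfloor$ are nonnegative and nondecreasing along each residue class of $i$ modulo $k$. They define a $k$-tuple of partitions, which determines $\lambda$. If the residue classes have sizes $n_1,\dots,n_k$, then
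$$\sum_{i=0}^{n-1}r\lfloor i/k\rfloor=\frac r2\sum_{c=1}^kn_c(n_c-1)\ge\frac r2\Big(\frac{n^2}k-n\Big).$$
Hence $\Psi$ is clustered of type $(q+r/k,\ q+r,\ k)$.

### 2.2 Properties of the entropy

From now on $\Psi$ is clustered. Its one-body density matrix $\gamma$ has trace $N$ and commutes with $SU(2)$. By Schur's lemma,
$$\gamma=\nu P. \tag{5}$$

**Lemma 1.** *The function $S$ is bounded and satisfies (F1)–(F4).*

*Proof.* Property (F1) holds because $\Psi$ is pure, and (F3) because $\Psi$ is invariant.

For (F2), factor the Fock space along the four sets
$$A\setminus B,\qquad A\cap B,\qquad B\setminus A,\qquad (A\cup B)^c,$$
in this order. Each of $A$, $B$, $A\cap B$ and $A\cup B$ is a block of consecutive factors. The ordinary partial trace onto such a block is the state (1). This is true for fermions too: the reordering sign depends only on the numbers of particles in the block and before it, so it cancels between $\Psi$ and $\overline\Psi$. Thus (F2) is strong subadditivity [22].

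Finally, $1_AP=UT_A^{1/2}$ for a partial isometry $U$. The Schmidt coefficients of $\Psi$ are therefore those of
$$\bigoplus_n\binom Nn^{1/2}\Big[(T_A^{1/2})^{\otimes n}\otimes(T_{A^c}^{1/2})^{\otimes(N-n)}\Big]\Psi .$$
This vector lies in a fixed finite-dimensional space and depends continuously on $1_A\in L^1$. This gives boundedness and (F4). ∎

## 3. Caps: proof of Theorem B(i)

Let $A$ be a cap centred at $z=0$, and put $\alpha=\mu(A)\in(0,1)$. By (1), $\rho_A$ is supported on $V=\bigoplus_{n,d}V_n^d$, where polynomials in $n$ variables are restricted to $A^n$. This sum is orthogonal, because $A$ and the weight are invariant under $z\mapsto e^{i\theta}z$. Let $\mathcal N$ and $\mathcal L$ be the operators equal to $n$ and $d$ on $V_n^d$.

Let $v_j$ be the normalized monomial $z^j$, for $0\le j\le p$. The variable $t=|z|^2/(1+|z|^2)$ is uniformly distributed under $\mu$, so
$$\lambda_j:=\langle v_j,T_Av_j\rangle=(p+1)\binom pj\int_0^\alpha t^j(1-t)^{p-j}dt.$$
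Therefore $\sum_j\lambda_j=(p+1)\alpha$ and $\sum_jj\lambda_j=(p+1)p\alpha^2/2$.

The expectations of $\mathcal N$ and $\mathcal L$ in $\rho_A$ equal the expectations in $\Psi$ of the one-body operators $\sum_i1_A(z_i)$ and $\sum_i1_A(z_i)z_i\partial_{z_i}$. By (5),
$$\langle\mathcal N\rangle=N\alpha,\qquad\langle\mathcal L\rangle=\tfrac12Np\alpha^2.$$

Define the excess degree $\mathcal M=\mathcal L-\frac12(\sigma\mathcal N^2-s\mathcal N)$. We use $\langle\mathcal N^2\rangle\ge\langle\mathcal N\rangle^2$ and $p=\sigma N-s$. The terms of order $N^2$ cancel:
$$\langle\mathcal M\rangle\le\tfrac12N(\sigma N-s)\alpha^2-\tfrac12\sigma N^2\alpha^2+\tfrac12sN\alpha=\tfrac12sN\alpha(1-\alpha). \tag{6}$$

Let $\beta,b>0$. By (2),
$$\log\operatorname{tr}_Ve^{-\beta\mathcal M-b\mathcal N}\le-\log(1-e^{-b})-\kappa\sum_{j\ge1}\log(1-e^{-\beta j})\le-\log(1-e^{-b})+\frac{\kappa\pi^2}{6\beta}.$$
The last step compares the sum with the integral over $(0,\infty)$.

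The Gibbs variational inequality states that $-\operatorname{tr}\rho\log\rho\le\operatorname{tr}\rho H+\log\operatorname{tr}e^{-H}$. Applied on $V$ with $H=\beta\mathcal M+b\mathcal N$, it gives
$$S(A)\le\Big[\tfrac12\beta sN\alpha(1-\alpha)+\frac{\kappa\pi^2}{6\beta}\Big]+\big[bN\alpha-\log(1-e^{-b})\big].$$
Minimizing over $\beta$ and $b$, we obtain
$$S(A)\le\pi\sqrt{\kappa sN\alpha(1-\alpha)/3}+g(N\alpha). \tag{7}$$
Since $\operatorname{Per}(A)=4\pi\sqrt{\alpha(1-\alpha)}$, this is Theorem B(i). ∎

The inequality $-\log(1-e^{-b})\le1/b$ gives $g(x)\le2\sqrt x$. A cap of radius $r$ has $\alpha=\sin^2(r/2)\le r^2/4$. Hence, for all radii, including those below the magnetic length,
$$S(D(u,r))\le(1+\sqrt{\kappa s})\sqrt N\,r. \tag{8}$$

Lemma 1, (8) and Theorem C give the upper bound in (3), because $N\le(1+s)p/\sigma$. For the Laughlin states, $(1+\sqrt m)\sqrt N\le2\sqrt{2p}=4/\ell$, so $C=4C_0$ works for all $m$.

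## 4. From caps to all sets: proof of Theorem C

We may normalize $K=1$. In this section, $C$ denotes absolute constants.

By (F1), (F2) and nonnegativity, each of $F(A\cup B)$, $F(A\cap B)$ and $F(A\setminus B)$ is at most $F(A)+F(B)$. By (F4), $F$ ignores null sets and is countably subadditive.

### 4.1 A seminorm

For a bounded measurable function $f:S^2\to\mathbb R$, put
$$[f]=\int_{\mathbb R}F(\{f>t\})\,dt.$$
The integrand is bounded, right-continuous and compactly supported. We have $[1_A]=F(A)$, and $[f]=0$ for constant $f$.

**Lemma 2.**

*(a) $[\,\cdot\,]$ is a seminorm.*

*(b) If $\Phi:\mathbb R\to\mathbb R$ is $L$-Lipschitz, then $[\Phi\circ f]\le L[f]$.*

*(c) $[fh]\le2\|f\|_\infty[h]+2\|h\|_\infty[f]$.*

*Proof.* (a) Positive homogeneity is clear, and $[-f]=[f]$ by (F1). On functions measurable with respect to a fixed finite partition, $[\,\cdot\,]$ is the Lovász extension of $F$. The Lovász extension of a submodular function is convex [19], so $[\,\cdot\,]$ is subadditive on simple functions.

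If $f_n\to f$ uniformly, then $|\{f_n>t\}\triangle\{f>t\}|\to0$ for all but countably many $t$. So $[f_n]\to[f]$ by (F4) and dominated convergence. Subadditivity follows in general.

(b) For $L'>L$, the maps $\Phi_\pm(t)=\frac12(L't\pm\Phi(t))$ are increasing and bi-Lipschitz. A change of variables gives
$$[\Phi_\pm\circ f]=\int F(\{f>t\})\,\Phi_\pm'(t)\,dt.$$
Since $\Phi=\Phi_+-\Phi_-$ and $\Phi_+'+\Phi_-'=L'$, we get $[\Phi\circ f]\le L'[f]$. Let $L'\downarrow L$.

(c) By homogeneity, assume $\|f\|_\infty=\|h\|_\infty=1$. Write $fh=\frac14(f+h)^2-\frac14(f-h)^2$. The function $t^2/4$ is $1$-Lipschitz on $[-2,2]$, so (a) and (b) apply. ∎

### 4.2 Lipschitz graphs

Given $o\in S^2$, choose Cartesian coordinates $(u_1,u_2,u_3)$ with $o=(0,0,1)$. Near $o$, use the chart
$$x=u_1,\qquad y=\arcsin\frac{u_2}{\sqrt{1-u_1^2}}. \tag{9}$$
In this chart, the rotations $R_t$ about the first axis act by $(x,y)\mapsto(x,y+t)$.

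**Lemma 3.** *Let $\varphi:\mathbb R\to\mathbb R$ be $L$-Lipschitz with $\varphi(0)=0$, and let $0<r\le1/2$. Then*
$$F\big(D(o,r/2)\cap\{y>\varphi(x)\}\big)\le C(1+L)r.$$

*Proof.* Let $D=D(o,r)$ and $q_\pm=(\pm\sin r,0,\cos r)$. Put
$$h_\pm(u)=(1-u\cdot q_\pm)\,1_D(u).$$
Then $0\le h_\pm\le1-\cos2r=2\sin^2r$. For $0<t<2\sin^2r$, the set $\{h_\pm>t\}$ is $D$ minus a closed cap of radius at most $2r$. So $F(\{h_\pm>t\})\le3r$, and $[h_\pm]\le6r\sin^2r$.

Since $h_--h_+=2(\sin r)\,u_11_D$, we get $[u_11_D]\le6r^2$. In the same way, $[u_21_D]\le6r^2$.

With $\theta(t)=(1-t^2)^{-1/2}-1$, we have
$$y1_D=\arcsin\big(u_21_D+u_21_D\cdot\theta(u_11_D)\big).$$
The arguments of $\theta$ and $\arcsin$ lie in $[-\frac12,\frac12]$, where both functions are Lipschitz. Lemma 2 gives $[y1_D]\le Cr^2$.

Now put $f=(y-\varphi(x))1_D=y1_D-\varphi(u_11_D)$. Then $[f]\le C(1+L)r^2$. Hence some $t\in(0,r/2)$ satisfies
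$$F(\{f>t\})\le C(1+L)r.$$

The rotation $R_t$ maps $D'=D(o,r/2)$ into $D$. It maps $D'\cap\{y>\varphi(x)\}$ onto $R_tD'\cap\{f>t\}$. By (F3), the quantity to be bounded is at most $r/2+F(\{f>t\})$. ∎

### 4.3 Simply connected domains

Following Jones, call $\Omega\subset\mathbb C$ an *$M$-Lipschitz domain* if
$$\Omega=\{w_0+\lambda te^{i\theta}:\ 0\le t<R(\theta)\},$$
where $\lambda>0$ and $R$ is a $2\pi$-periodic $M$-Lipschitz function with $\frac1{1+M}\le R\le1$. Length means one-dimensional Hausdorff measure.

**Jones's theorem** [20, Theorem 2]. *There is an absolute constant $M$ with the following property. Let $U\subset\mathbb C$ be a bounded simply connected domain whose boundary has finite length. Up to a set of zero area, $U$ is a countable disjoint union of $M$-Lipschitz domains $\Omega_j$ satisfying*
$$\sum_j\operatorname{length}(\partial\Omega_j)\le M\operatorname{length}(\partial U).$$

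**Lemma 4.** *If $U$ is a simply connected domain contained in an open hemisphere, then $F(U)\le C\operatorname{length}(\partial U)$.*

*Proof.* Identify the hemisphere with the unit disc by stereographic projection. This map is conformal and changes lengths by a factor of at most $2$.

An $M$-Lipschitz domain has boundary length at least $2\pi\lambda/(1+M)$. By Jones's theorem and countable subadditivity, it therefore suffices to prove $F(\Omega)\le C\lambda$ for each $M$-Lipschitz domain $\Omega$ in the unit disc. Note that $\lambda\le1+M$.

*Step 1: near each boundary point, $\Omega$ is the region above a graph in a chart (9).* Fix $b\in\partial\Omega$ and put
$$G(w)=\lambda R(\arg(w-w_0))-|w-w_0|.$$
Near $b$ we have $\Omega=\{G>0\}$. Along a unit direction making an angle $\vartheta$ with $w_0-w$, the function $G$ increases at rate at least
$$\cos\vartheta-\frac{\lambda M|\sin\vartheta|}{|w-w_0|}.$$
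So there are absolute constants $\epsilon,\delta>0$ with this property: in the disc $\{|w-b|<\epsilon\lambda\}$, $G$ strictly increases along every segment whose direction is within angle $2\delta$ of $w_0-b$.

Take the chart (9) centred at $b$, with $\partial_y$ pointing along $w_0-b$. The transition map $(x,y)\mapsto w$ has uniformly bounded second derivatives near the origin. Its differential at the origin is a similarity with ratio in $[\frac12,1]$.

Take $r=\epsilon'\lambda\le1/2$ with $\epsilon'$ a small enough absolute constant, and let $Q=[-r,r]^2$ and $L=\cot\delta$. Then, for points of $Q$,
$$y-y'>L|x-x'|\quad\Longrightarrow\quad G(x,y)>G(x',y'). \tag{10}$$
Define the $L$-Lipschitz function
$$\varphi(x)=\inf\{y'+L|x-x'|:\ (x',y')\in Q,\ G(x',y')\ge0\}.$$
On $Q$, the inequality $y>\varphi(x)$ implies $G>0$ by (10). Conversely, $G\ge0$ implies $y\ge\varphi(x)$ by definition. Since $G(0,0)=0$, it follows that $\varphi(0)=0$. It also follows that $\Omega$ agrees with $\{y>\varphi(x)\}$ in $Q$, up to a null set.

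The square $Q$ contains $D(b,r)$, so Lemma 3 gives
$$F(\Omega\cap D(b,r/2))\le Cr.$$

*Step 2: covering.* Cover $\Omega$ by at most $C$ caps of radius $r/4$ centred in $\Omega$. Each of them either lies in $\Omega$ or contains a point $b\in\partial\Omega$. In the second case, replace it by the larger cap $D(b,r/2)$. Intersecting with $\Omega$, we write $\Omega$ as a union of at most $C$ sets, on each of which $F\le Cr$. Thus $F(\Omega)\le C\lambda$. ∎

### 4.4 Arbitrary sets

Let $\Gamma$ be a smooth Jordan curve of length $\Lambda$. By (F1), the two domains it bounds have the same value of $F$. We claim that this value is at most $C\Lambda$.

If $\Lambda<\pi$, then $\Gamma$ lies in a closed cap of radius $\Lambda/2<\pi/2$. So does one of the two domains, and Lemma 4 applies.

If $\Lambda\ge\pi$, choose by Sard's theorem a great circle $\Gamma'$ that meets $\Gamma$ and is transversal to it. Since $\Gamma\cup\Gamma'$ is connected, the finitely many components of its complement are simply connected. Each lies in an open hemisphere. Their boundary lengths sum to at most $2(\Lambda+2\pi)\le6\Lambda$. Up to a null set, a domain bounded by $\Gamma$ is a union of such components. The claim again follows from Lemma 4.

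Now let $A$ be a smooth open set with boundary curves $\Gamma_1,\dots,\Gamma_h$. Let $U_i$ be a domain bounded by $\Gamma_i$. Comparing jumps across the curves gives
$$1_A=\text{const}+\sum_i\pm1_{U_i}\quad\text{almost everywhere}.$$
Hence $F(A)=[1_A]\le\sum_iF(U_i)\le C\operatorname{Per}(A)$.

Finally, every set of finite perimeter is an $L^1$ limit of smooth sets whose perimeters converge to its own. This is the standard consequence of mollification, the coarea formula and Sard's theorem. Property (F4) completes the proof of Theorem C. ∎

## 5. Lower bounds

Fix $A$ and a Schmidt decomposition $\Psi=\sum_i\sqrt{w_i}\,\xi_i\otimes\eta_i$ in which each $\xi_i$ and $\eta_i$ has a definite particle number. We write $a(f)$ for the annihilation operator of $f\in\mathfrak h$; it is antilinear in $f$.

**Lemma 5.** *Suppose that a measurement has a bounded real outcome $Z$, and that $\mathbb E\,e^Z\le1$ in each state $\xi_i\otimes\eta_i$. Then $S(A)\ge\mathbb E_\Psi Z$.*

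*Proof.* Let $\tau=\sum_iw_i|\xi_i\otimes\eta_i\rangle\langle\xi_i\otimes\eta_i|$. The relative entropy of $\Psi$ with respect to $\tau$ is $-\langle\Psi,(\log\tau)\Psi\rangle=S(A)$. Relative entropy does not increase under measurement. By Jensen's inequality, the relative entropy of the two outcome distributions is at least $\mathbb E_\Psi Z-\log\mathbb E_\tau e^Z\ge\mathbb E_\Psi Z$. ∎

### 5.1 Fermions

We prove that every pure $N$-fermion state with one-body density matrix $\gamma$ of finite rank satisfies
$$S(A)\ge2\,\|1_{A^c}\gamma1_A\|_{\mathrm{HS}}^2. \tag{11}$$
By (5), this gives Theorem B(ii). A bound of the same form appears in [23]. Our proof uses the partial time reversal of [24].

Take a singular value decomposition $1_{A^c}\gamma1_A=\sum_{j=1}^Jt_j|g_j\rangle\langle f_j|$ with $t_j>0$. Put $a_j=a(f_j)$ and $b_j=a(g_j)$, so that $\langle\Psi,a_j^*b_j\Psi\rangle=t_j$. Let
$$K=2\sum_jt_j(a_j^*b_j+b_j^*a_j),\qquad\text{so that}\qquad\langle\Psi,K\Psi\rangle=4\sum_jt_j^2.$$

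Define mutually anticommuting self-adjoint unitaries
$$x_{2j-1}=a_j+a_j^*,\quad x_{2j}=i(a_j^*-a_j),\quad y_{2j-1}=i(b_j^*-b_j),\quad y_{2j}=-(b_j+b_j^*).$$
The operators $O_l=ix_ly_l$ are commuting self-adjoint unitaries. A direct computation gives $K=\sum_l\theta_lO_l$, where $\theta_{2j-1}=\theta_{2j}=t_j$.

Let $\omega$ be the state defined by $\xi_i\otimes\eta_i$. On the algebra generated by the $x_l$ and $y_l$, it is the product of an even state $\omega_1$ on the algebra of the $x_l$ and an even state $\omega_2$ on the algebra of the $y_l$.

Let $\mathrm{rev}$ be the linear anti-automorphism of the second algebra that fixes each $y_l$. It commutes with adjoints, so it preserves positivity. It multiplies a product of $d$ distinct generators by $(-1)^{d(d-1)/2}$, which equals $i^d$ for even $d$. Thus $\omega_2\circ\mathrm{rev}$ is an even state. Let $\omega'$ be the product state of $\omega_1$ and $\omega_2\circ\mathrm{rev}$.

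For $O_I=\prod_{l\in I}O_l$ we then have
$$\omega(O_I)=i^{|I|}\omega'(O_I),$$
where both sides vanish if $|I|$ is odd. Expanding $e^K=\prod_l(\cosh\theta_l+O_l\sinh\theta_l)$ gives
$$\omega(e^K)=\omega'\Big(\prod_l(\cosh\theta_l+iO_l\sinh\theta_l)\Big)\le\prod_l\sqrt{\cosh2\theta_l}\le\exp\Big(2\sum_jt_j^2\Big).$$
The first inequality bounds each factor by its operator norm.

Apply Lemma 5 to the measurement of $K-2\sum_jt_j^2$. This proves (11). ∎

We now deduce the lower bound in (3) for fermions. The explicit kernel of $P$ gives
$$\operatorname{tr}(T_A-T_A^2)=(p+1)^2\iint_{A\times A^c}\cos^{2p}\frac{d(u,v)}2\,d\mu(u)\,d\mu(v).$$
For $d(u,v)\le2\ell$, the integrand is bounded below by an absolute positive constant. Write $|D|$ for the area of a cap of radius $\ell$. Then
$$\tfrac3{16}|D|^2|\partial_\ell A|\le\int_{S^2}|A\cap D(w,\ell)|\,|A^c\cap D(w,\ell)|\,dw\le|D|\iint_{A\times A^c}1_{\{d(u,v)\le2\ell\}}\,du\,dv.$$
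Hence $\operatorname{tr}(T_A-T_A^2)\ge c\,\ell^{-2}|\partial_\ell A|$. Since
$$\nu\ge\nu_0:=1/(\sigma+1),$$
the lower bound in (3) follows.

### 5.2 Bosons

We construct an entanglement witness near each point of $\partial_\ell A$, and then add the contributions of disjoint caps. In this subsection, constants depend only on $\sigma$ and $s$ unless a subscript indicates otherwise.

Let $e_u\in H_p$ be the normalized coherent state at $u$. If $u$ has coordinate $z$, then
$$|\langle e_u,h\rangle|=(p+1)^{-1/2}|h(z)|(1+|z|^2)^{-p/2}\qquad(h\in H_p).$$

Put $k=\lfloor s/\sigma\rfloor$. Since $p\ge1$, we have $k+1\le N$. For $n=k+1$, the exponent $(\sigma n^2-sn)/2$ is positive. Letting $t\to0$ in (2) gives $V_{k+1}^0=0$. Thus $\Psi$ vanishes when $k+1$ variables equal $0$. By invariance,
$$a(e_u)^{k+1}\Psi=0\quad\text{for all }u\in S^2.$$

Let $\mathcal Z$ be the space of vectors in the Fock space of $H_p$ that have at most $N$ particles and are killed by every $a(e_u)^{k+1}$. It contains $\Psi$. It is invariant under every $a(f)$, $f\in\mathfrak h$, because annihilation operators commute. On $\mathcal Z$, the mode $e_u$ holds at most $k$ particles, so
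$$\|a(e_u)|_{\mathcal Z}\|\le\sqrt k. \tag{12}$$

**Lemma 6.** *For every $\epsilon>0$ there is $C_\epsilon$, depending only on $\epsilon$ and $k$, with the following property. If $E\subset D(u,\ell)$ and $|E|\ge\frac14|D(u,\ell)|$, then some $\phi\in1_E\mathfrak h$ satisfies*
$$\|\phi\|\le C_\epsilon,\qquad\|(a(\phi)-a(e_u))|_{\mathcal Z}\|\le\epsilon.$$

*Proof.* Fix $c_0,\eta>0$. We first claim that there is a constant $C$ such that
$$|H(0)|\le\eta\sup|H|+C\|H\|_{L^2(E')} \tag{13}$$
for all bounded holomorphic $H$ on the unit disc and all subsets $E'$ of the disc with area at least $c_0$.

Otherwise there are $H_n$ and $E_n'$ with $\sup|H_n|=1$, $|H_n(0)|\ge\eta$ and $\|H_n\|_{L^2(E_n')}\to0$. By Montel's theorem and dominated convergence, a subsequence converges locally uniformly and in $L^2$ to a holomorphic $H\not\equiv0$. Then $\|H\|_{L^2(E_n')}\to0$. This is impossible, because $H\ne0$ almost everywhere and each $E_n'$ has area at least $c_0$.

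Rotate $u$ to $z=0$, so that $D(u,\ell)=\{|z|<\tan(\ell/2)\}$. On this cap, the weight $(1+|z|^2)^{-p}$ lies between absolute positive constants. The same is true of $p\tan^2(\ell/2)$. Apply (13) to
$$H(\zeta)=(p+1)^{-1/2}h(\zeta\tan(\ell/2)).$$
For every $\eta>0$ this gives
$$|\langle e_u,h\rangle|\le\eta\sup_v|\langle e_v,h\rangle|+C_\eta\|1_Eh\|\qquad(h\in H_p),$$
where $C_\eta$ depends only on $\eta$.

By the Hahn–Banach theorem, a linear functional dominated by a sum of two seminorms is a sum of two functionals, one dominated by each. So there is $\phi\in1_E\mathfrak h$ with $\|\phi\|\le C_\eta$ and
$$|\langle e_u-\phi,h\rangle|\le\eta\sup_v|\langle e_v,h\rangle|\qquad(h\in H_p).$$

Let $\Xi,\Xi'\in\mathcal Z$ be unit vectors. The antilinear functional $f\mapsto\langle\Xi',a(f)\Xi\rangle$ depends only on $Pf$, so it equals $\langle f,h\rangle$ for some $h\in H_p$. By (12), $\sup_v|\langle e_v,h\rangle|\le\sqrt k$. Thus
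$$|\langle\Xi',(a(e_u)-a(\phi))\Xi\rangle|\le\eta\sqrt k.$$
Choose $\eta$ with $\eta\sqrt k\le\epsilon$. ∎

**A local witness.** Let $G_j=\|a(e_u)^j\Psi\|^2$, which does not depend on $u$. We have $G_1=\nu\ge\nu_0$, and $G_j=0$ for $j>k$.

Let $j$ be the first of the numbers $1,2,4,\dots$ for which $G_{2j}\le G_j^2/2$. By induction over the earlier numbers, $G_j\ge2(\nu_0/2)^j>0$. Hence $j\le k$, and
$$G_j^2-G_{2j}\ge2\delta,\qquad\delta:=(\nu_0/2)^{2k}. \tag{14}$$

Let $u\in\partial_\ell A$, $0<\epsilon\le1$ and $R\ge1$. Lemma 6 gives a function $\phi$ for the set $A\cap D(u,\ell)$ and a function $\psi$ for the set $A^c\cap D(u,\ell)$. Define
$$X=1_{[0,R]}\big(a(\phi)^*a(\phi)\big)\,a(\phi)^j,\qquad Y=1_{[0,R]}\big(a(\psi)^*a(\psi)\big)\,a(\psi)^j.$$
These operators act on the Fock spaces of $A$ and of $A^c$ respectively. By the commutation relations, their norms are at most $(R+kC_\epsilon^2)^{k/2}$.

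Markov's inequality gives
$$\|X\Psi-a(\phi)^j\Psi\|^2\le R^{-1}\|a(\phi)^{j+1}\Psi\|^2,$$
and likewise for $Y$. Also $\|XY\Psi\|\le\|a(\phi)^ja(\psi)^j\Psi\|$, since operators on the two sides commute. Using (12), Lemma 6 and the invariance of $\mathcal Z$, we obtain
$$\|X\Psi-a(e_u)^j\Psi\|+\|Y\Psi-a(e_u)^j\Psi\|\le C(\epsilon+R^{-1/2}),\qquad\|XY\Psi\|^2\le G_{2j}+C\epsilon. \tag{15}$$

Following the criterion of Hillery and Zubairy [25], put
$$W_u=X^*X\,Y^*Y-G_j(X^*Y+XY^*)+G_j^2.$$
In every product state,
$$\langle W_u\rangle\ge\big(|\langle X\rangle\langle Y\rangle|-G_j\big)^2\ge0.$$
In the state $\Psi$, (14) and (15) give
$$\langle\Psi,W_u\Psi\rangle\le-2\delta+C(\epsilon+R^{-1/2}).$$
Fix $\epsilon$ and $R$, depending only on $\sigma$ and $s$, so that this is at most $-\delta$.

**Adding the witnesses.** This step is in the spirit of Piani [26]. Write
$$W_u=X^*X\cdot Y^*Y-2G_j\operatorname{Re}X\cdot\operatorname{Re}Y-2G_j\operatorname{Im}X\cdot\operatorname{Im}Y+G_j^2.$$
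Each of the four terms is a product of an observable in $A$ and an observable in $A^c$.

Choose one term uniformly at random, and measure its two factors separately by projective measurements. Let $Z_u$ be four times the product of the outcomes. In any state, $Z_u$ has mean $\langle W_u\rangle$. It satisfies $|Z_u|\le b$, where $b$ depends only on $\sigma$ and $s$.

Let $u_1,\dots,u_J$ be a maximal $2\ell$-separated subset of $\partial_\ell A$. The caps $D(u_i,\ell)$ are disjoint, and $J\ge|\partial_\ell A|/(4\pi\ell^2)$. Perform the $J$ measurements in turn. Observables in different caps commute, so $\mathbb E_\Psi Z_{u_i}\le-\delta$ for each $i$.

A product state remains a product state after each measurement. So, starting from a product state, each $Z_{u_i}$ has nonnegative conditional mean given the earlier choices and outcomes. Hoeffding's lemma then gives
$$\mathbb E\exp\Big(-\theta\sum_iZ_{u_i}\Big)\le e^{J\theta^2b^2/2}\qquad(\theta>0).$$

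Apply Lemma 5 to $Z=-\theta\sum_iZ_{u_i}-J\theta^2b^2/2$ with $\theta=\delta/b^2$. We obtain
$$S(A)\ge\frac{J\delta^2}{2b^2}\ge c\,\frac{|\partial_\ell A|}{\ell^2}.$$
This completes the proof of (3). ∎

### 5.3 Proof of (4)

Let $\chi_\ell(u)=|A\cap D(u,\ell)|/|D(u,\ell)|$. This function is $(C/\ell)$-Lipschitz, with $C$ absolute, and it tends to $1_A$ in $L^1$ as $\ell\to0$. The truncation
$$f_\ell=\min\{1,\max\{0,\,2\chi_\ell-\tfrac12\}\}$$
also tends to $1_A$ in $L^1$, and its gradient vanishes outside $\partial_\ell A$. By lower semicontinuity of the total variation,
$$\operatorname{Per}(A)\le\liminf_{\ell\to0}\int_{S^2}|\nabla f_\ell|\le2C\liminf_{\ell\to0}\frac{|\partial_\ell A|}{\ell}.$$
This holds also when $\operatorname{Per}(A)=\infty$. Together with (3), it proves (4) and completes the proof of Theorem A. ∎
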